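\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,mathrsfs,amsthm,tikz-cd}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{THM}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\iso}{\xrightarrow{\sim}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}

\title{The $m$-step Solvable Reconstruction of Number Fields\\ via Quadratic Residues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
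We give a short proof of the theorem of Mao and Sa\"idi that a number field and its maximal $m$-step solvable extension can be reconstructed from the maximal $(m+9)$-step solvable quotient of its absolute Galois group. The proof uses only classical algebraic number theory. It works for every $m\geq 0$, with $m+2$ steps in place of $m+9$. The ring of integers is obtained directly, as a subring of a product of prime fields.
\end{abstract}

\tableofcontents

\section*{Conventions}

\textbf{Groups}
\begin{itemize}
\item Homomorphisms of profinite groups are continuous. The closed derived series of a profinite group $G$ is $G=G^{[0]}\supset G^{[1]}\supset\cdots$, and $G^m:=G/G^{[m]}$.
\item $\HH^i(G)$ denotes continuous cohomology with coefficients in $\F_2$, and $\smile$ is the cup product. Thus $\HH^1(G)=\mathrm{Hom}(G,\F_2)=\HH^1(G^m)$ for $m\geq1$.
\end{itemize}
\textbf{Number Fields}
\begin{itemize}
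\item Number fields lie in a fixed algebraic closure of $\Q$. A number field $K$ has ring of integers $\OO_K$ and absolute Galois group $G_K$. The fixed field of $G_K^{[m]}$ is $K_m$, so $G_K^m=\Gal(K_m/K)$.
\item $\PP_K$ is the set of finite and real primes of $K$; complex primes are left out. The completion at $v$ is $K_v$.
\item $X_K$ is the set of primes of $K$ above the odd prime numbers that split completely in $K$. For $v\in X_K$, let $p_v$ be the prime number below $v$. Then $K_v=\Q_{p_v}$, with residue field $\F_{p_v}=\Z/p_v\Z$.
\item For $a\in K^\times$, let $\chi_a$ be its image under the Kummer isomorphism $K^\times/K^{\times2}\iso\HH^1(G_K)$. For $\beta\in\HH^2(G_K)=\mathrm{Br}(K)[2]$, let $\Ram(\beta)\subset\PP_K$ be the set of primes at which $\beta$ is non-trivial.
\end{itemize}
\textbf{Classical Facts}
\begin{itemize}
\item[(F1)] (Weak approximation, \cite[II.3.4]{ANT}.) For a finite set $S\subset\PP_K$, the map $K^\times\to\prod_{v\in S}K_v^\times/K_v^{\times2}$ is surjective. Every factor of this product is non-trivial.
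\item[(F2)] (Albert--Brauer--Hasse--Noether, \cite[7.1.4, 8.1.17]{NSW}, \cite[XIV, \S1]{Se}.) The map $\Ram$ is an isomorphism from $\HH^2(G_K)$ onto the group of finite subsets of $\PP_K$ of even cardinality, under symmetric difference. Moreover,
$$
\beta\in\chi_a\smile\HH^1(G_K)\iff a\notin K_v^{\times2}\ \text{ for all }v\in\Ram(\beta).
$$
(Both sides say that $K(\sqrt a)$ splits $\beta$.)
\item[(F3)] (Local class field theory, \cite[Chapters II and V]{ANT}.) If $k/\Q_p$ has finite degree $d$, the abelianised absolute Galois group of $k$ is the product of $\widehat{\Z}\times\Z_p^{\oplus d}$ and a finite group. Also $\Gal(\Q_p(\mu_\infty)/\Q_p)\cong\widehat\Z\times\Z_p^\times$.
\item[(F4)] (Density of split primes, \cite[VII, \S13]{ANT}.) The primes of $K$ of absolute degree one have Dirichlet density $1$. The primes that split completely in a finite Galois extension $E/K$ have density $1/[E:K]$. In particular, $X_K$ is infinite.
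\end{itemize}

\section{Introduction}

The anabelian geometry of number fields asks how to recover a number field from its Galois groups. Its starting point is the following result.

\begin{thm}[Neukirch--Uchida, see {\cite[Chapter XII]{NSW}}]
For number fields $K$ and $L$, every isomorphism $G_K\iso G_L$ is induced by a unique isomorphism of algebraic closures carrying $K$ onto $L$.
\end{thm}

A solvable quotient of bounded length already determines the field.

\begin{thm}[Sa\"idi--Tamagawa, \cite{ST}]\label{thm:ST}
Let $m\geq0$. An isomorphism $G_K^m\iso G_L^m$ which lifts to an isomorphism $G_K^{m+3}\iso G_L^{m+3}$ is induced by a field isomorphism $K_m\iso L_m$. The latter is unique if $m\geq2$.
\end{thm}

For $m\geq1$, Mao \cite{Mao} recently replaced $m+3$ by $m+2$. These statements are \textbf{bi-anabelian}: they compare two fields that are given in advance. A \textbf{mono-anabelian} statement builds the field out of one abstract group. Hoshi \cite{Ho1,Ho2} did this for $G_K$ and for its maximal prosolvable quotient. His method was then carried over to quotients of bounded length.

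\begin{thm}[Mao--Sa\"idi, {\cite[Theorems 1 and 2]{MS}}]\label{thm:MS}
For $m\geq3$, the extension $K_m/K$ with its Galois action can be reconstructed, group-theoretically and functorially, from $G_K^{m+9}$. If $K$ is $\Q$ or imaginary quadratic, then $K$ can be reconstructed from $G_K^6$.
\end{thm}

The proof of the first assertion in \cite{MS} begins with the characterisation of decomposition groups in \cite{ST}. It goes on to construct local and global cyclotomes, Kummer containers, the maximal $(m+3)$-step solvable extension of $\Q$, and solvable extensions of $p$-adic fields. Finally it uses Theorem \ref{thm:ST} to find copies of $K_m$ in these local fields and to glue them.

This paper gives a proof that needs none of these ingredients. It yields the following statements, which contain Theorem \ref{thm:MS} as the cases $n=m+9$ and $n=6$.

\begin{THM}\label{THM1}
Let $m\geq0$ and $n\geq m+2$. To each profinite group $G$ isomorphic to $G_K^n$ for some number field $K$, one can attach group-theoretically a field $F_m(G)$ with an action of $G^m$, with the following properties.

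(1) The fixed field $F(G):=F_m(G)^{G^m}$ is a number field, and the action identifies $G^m$ with $\Gal(F_m(G)/F(G))$.

(2) Every isomorphism $\theta:G\iso G_K^n$ induces a $\theta$-equivariant field isomorphism $\iota_\theta$, giving a commutative diagram
$$
\begin{tikzcd}
F_m(G) \arrow[r,"\sim","\iota_\theta"'] & K_m \\
F(G) \arrow[u,hookrightarrow] \arrow[r,"\sim"] & K. \arrow[u,hookrightarrow]
\end{tikzcd}
$$

(3) Every isomorphism $\sigma:G_0\iso G$ induces a $\sigma$-equivariant isomorphism $F_m(\sigma):F_m(G_0)\iso F_m(G)$, compatibly with composition, and $\iota_\theta\circ F_m(\sigma)=\iota_{\theta\circ\sigma}$.

(4) If $m\geq2$, then $\iota_\theta$ and $F_m(\sigma)$ are determined by their equivariance. In particular, they depend only on the maps induced by $\theta$ and $\sigma$ on the $m$-step solvable quotients.
\end{THM}

\begin{THM}\label{THM2}
For every number field $K$ and every $n\geq2$, the ring $\OO_K$ and the field $K$ can be reconstructed group-theoretically from $G_K^n$.
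\end{THM}

We prove Theorem \ref{THM2} first. In Section 2, cup products of quadratic characters give the primes of $K$ and their odd residue characteristics. This gives the ring $\prod_{v\in X_K}\F_{p_v}$, which contains $\OO_K$, so addition and multiplication need no separate reconstruction. In Section 3 we recognise the elements $x$ of $\OO_K$ in this ring: $x$ satisfies a polynomial equation, and for every $c\in\Z$ the Legendre symbols of $x+c$ come from a global quadratic character. In Section 4 we obtain Theorem \ref{THM1} as a direct limit over open subgroups.

Several ideas here have earlier sources. Detecting primes with the Brauer group goes back to Neukirch. That square classes and quaternion algebras determine the primes is known from the work of Perlis, Szymiczek, Conner and Litherland on Witt equivalence \cite{PSCL,Sz}, and Proposition \ref{prop:primes} is a form of this fact. That small Galois groups see the relations between cup products is familiar from Min\'a\v{c} and Spira \cite{MSp}. Reading the residue characteristic from a $\Z_p$-rank is standard, see \cite[Proposition 1.1]{ST}.

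The closest predecessors of Section 3 are the work of Smit and Zheng. Smit \cite{Sm} showed that an isomorphism between groups of quadratic characters which preserves $L$-series comes from a field isomorphism; see also \cite{Ho3}. Zheng \cite{Zh} reconstructs $K$ from $G_K^1$ together with its $L$-series. He works in a reduced product of residue fields at split primes, uses an algebraicity condition there, and reaches $K_1$ by a direct limit. His route passes through id\`eles, the reciprocity kernel and a descent for $S$-units. The criterion of Theorem \ref{thm:integers} avoids these steps. No result from the anabelian or Witt equivalence literature is used in our proofs.

Theorem \ref{THM2} shows that $G_K^2\cong G_L^2$ implies $K\cong L$, which answers Question 1 of \cite{ST}. The same implication fails for $G_K^1$, see \cite{AS}. Pop and Topaz have announced ``minimalistic'' forms of the Neukirch--Uchida theorem. We have not been able to consult that work, and claim no priority for this bi-anabelian consequence.

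\section{Reconstruction of Primes}

In this section and the next, $L$ is a number field and $\Gamma=G_L^2$. Every numbered definition refers only to the profinite group $\Gamma$. The field $L$ serves to identify the objects so defined.

We shall represent a prime $v\in\PP_L$ by the group of quadratic characters which are trivial at $v$:
$$
W_v:=\{\chi_a : a\in L^\times\cap L_v^{\times2}\}\subset\HH^1(G_L)=\HH^1(\Gamma).
$$
By (F1),
\begin{equation}\label{eq:indep}
W_v\neq\HH^1(\Gamma),\qquad W_v+W_{v'}=\HH^1(\Gamma)\quad\text{for }v\neq v'.
\end{equation}

\begin{defn}
Let $U\subset\Gamma$ be an open subgroup and $W\subset\HH^1(\Gamma)$ a subgroup. We write $B(U,W)$ for the subgroup of $\HH^2(U)$ generated by the classes
$$
\chi|_U\smile\psi\qquad(\chi\in W,\ \psi\in\HH^1(U)),
$$
and we put $B(U):=B(U,\HH^1(\Gamma))$.
\end{defn}

\begin{lem}\label{lem:brauer}
Let $M/L$ be a finite abelian extension of odd degree, and let $U=\Gal(L_2/M)$. Then inflation is an isomorphism $B(U)\iso\HH^2(G_M)$. For $v\in\PP_L$, it maps $B(U,W_v)$ onto the group of classes $\beta$ such that $\Ram(\beta)$ contains no prime above $v$.
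\end{lem}

\begin{proof}
Let $\beta\in B(U)$, and let $1\to\F_2\to E\to U\to1$ be the corresponding central extension. Every $\chi\in\HH^1(\Gamma)$ vanishes on the abelian group $A:=\Gal(L_2/L_1)\subset U$, so $\beta|_A=0$. The inverse image of $A$ in $E$ is therefore the abelian group $\F_2\times A$. Suppose that $\beta$ inflates to zero, that is, the projection $G_M\to U$ lifts to a homomorphism $s:G_M\to E$. Then $s(G_L^{[1]})\subset\F_2\times A$ is abelian, so $s$ kills $G_L^{[2]}$. Hence $s$ factors through $U$ and splits $E$, and $\beta=0$. This proves injectivity.

Every quadratic extension of $M$ lies in $L_2$, so $\HH^1(U)=\HH^1(G_M)$. Given $\beta\in\HH^2(G_M)$, use (F1) to choose $a\in L^\times$ which is a non-square at each prime below $\Ram(\beta)$. The local degrees of $M/L$ are odd, so $a$ is a non-square at each prime of $\Ram(\beta)$. By (F2), $\beta$ is the inflation of $\chi_a|_U\smile\psi$ for some $\psi\in\HH^1(U)$. This proves surjectivity.

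If $\Ram(\beta)$ contains no prime above $v$, we may also require $a$ to be a square at $v$, so $\beta$ comes from $B(U,W_v)$. Conversely, the generators of $B(U,W_v)$ are trivial at all primes above $v$.
\end{proof}

\begin{defn}
For $\beta\in B(\Gamma)$, we put
$$
Z(\beta):=\{\chi\in\HH^1(\Gamma):\beta\notin\chi\smile\HH^1(\Gamma)\}.
$$
We write $\PP(\Gamma)$ for the set of subgroups $W\subset\HH^1(\Gamma)$ such that $W\cup W'=Z(\beta)$ for some subgroup $W'\subset\HH^1(\Gamma)$ and some $\beta\in B(\Gamma)$.
\end{defn}

\begin{prop}\label{prop:primes}
The map $v\mapsto W_v$ is a bijection $\PP_L\iso\PP(\Gamma)$.
\end{prop}

\begin{proof}
Identify $B(\Gamma)$ with $\HH^2(G_L)$ by Lemma \ref{lem:brauer}. Then (F2) says that
$$
Z(\beta)=\bigcup_{v\in\Ram(\beta)}W_v.
$$
Every pair of primes occurs as some $\Ram(\beta)$, so each $W_v$ belongs to $\PP(\Gamma)$. The map is injective by \eqref{eq:indep}.

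For surjectivity, recall that a subgroup contained in a union of two subgroups is contained in one of them. Suppose that $W\cup W'=Z(\beta)$. Then $\beta\neq0$, and $W,W'$ are proper subgroups by (F1). Each $W_v$ with $v\in\Ram(\beta)$ lies in $W$ or in $W'$, and by \eqref{eq:indep} no two lie in the same one. Hence $\Ram(\beta)=\{v,v'\}$ with $W_v\subset W$ and $W_{v'}\subset W'$. Now $W\subset W_v\cup W_{v'}$, and $W\not\subset W_{v'}$ by \eqref{eq:indep}. Thus $W=W_v$.
\end{proof}

Next we find the residue characteristic of $v$, by counting the primes above $v$ in abelian extensions.

\begin{defn}
Let $p$ be an odd prime number, and let $\Gamma^{\mathrm{ab},p}$ be the maximal abelian pro-$p$ quotient of $\Gamma$. For $W\in\PP(\Gamma)$, we write $D_p(W)$ for the intersection of the open subgroups of $\Gamma^{\mathrm{ab},p}$ whose inverse image $U\subset\Gamma$ satisfies
\begin{equation}\label{eq:split}
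\dim_{\F_2}B(U)/B(U,W)=[\Gamma:U].
\end{equation}
We write $\PP_p(\Gamma)$ for the set of $W\in\PP(\Gamma)$ such that $D_p(W)$ surjects onto $\Z_p\times\Z_p$.
\end{defn}

\begin{prop}\label{prop:char}
Let $v\in\PP_L$ and let $p$ be an odd prime number. Then $W_v\in\PP_p(\Gamma)$ if and only if $v$ lies above $p$.
\end{prop}

\begin{proof}
Let $U$ be the inverse image of an open subgroup of $\Gamma^{\mathrm{ab},p}$, with fixed field $M$. By Lemma \ref{lem:brauer} and (F2), $B(U)/B(U,W_v)$ is isomorphic to the group of all sets of primes of $M$ above $v$; the parity can always be corrected at another prime. Its dimension is thus the number of primes above $v$. So \eqref{eq:split} holds for $W_v$ exactly when $v$ splits completely in $M$. It follows that $D_p(W_v)$ is the decomposition group of $v$ in $\Gamma^{\mathrm{ab},p}$, which is the pro-$p$ part of the decomposition group $D$ of $v$ in $G_L^1$.

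If $v$ is real, then $D$ is finite. If $v$ is finite and $v\nmid p$, then $D$ has no quotient $\Z_p\times\Z_p$, by (F3). If $v\mid p$, then $D$ surjects onto $\Gal(L_v(\mu_\infty)/L_v)$. This is an open subgroup of $\widehat\Z\times\Z_p^\times$, so it surjects onto $\Z_p\times\Z_p$.
\end{proof}

\begin{defn}
We write $X(\Gamma)$ for the union of those sets $\PP_p(\Gamma)$, with $p$ odd, which have the largest cardinality. For $W\in X(\Gamma)$, we write $p_W$ for the prime number $p$ with $W\in\PP_p(\Gamma)$.
\end{defn}

At most $[L:\Q]$ primes of $L$ lie above $p$. Equality holds exactly when $p$ splits completely, and this happens for infinitely many $p$. Hence $v\mapsto W_v$ is a bijection
\begin{equation}\label{eq:X}
X_L\iso X(\Gamma),\qquad\text{and}\quad p_{W_v}=p_v.
\end{equation}

\section{Reconstruction of Rings of Integers}

In this section we prove Theorem \ref{THM2}.

\begin{defn}\label{def:O}
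Consider the ring
$$
R(\Gamma):=\prod_{W\in X(\Gamma)}\F_{p_W}.
$$
We write $\OO(\Gamma)$ for the set of $x=(x_W)\in R(\Gamma)$ which satisfy the following two conditions.

(a) There is a monic $f\in\Z[T]$ with $f(x)=0$ which is a product of linear factors modulo $p_W$ for every $W\in X(\Gamma)$.

(b) For every $c\in\Z$ there is $\chi\in\HH^1(\Gamma)$ such that, for all $W\in X(\Gamma)$ with $x_W+c\neq0$,
$$
x_W+c\ \text{ is a square in }\F_{p_W}\iff\chi\in W.
$$
\end{defn}

By \eqref{eq:X}, we may index the components of $R(\Gamma)$ by $X_L$. Reduction then gives a ring homomorphism
$$
\rho_L:\OO_L\to R(\Gamma),\qquad\alpha\mapsto(\alpha\bmod v)_{v\in X_L},
$$
which is injective because $X_L$ is infinite. To find its image, we use the fact that the square classes of the translates $\alpha+c$ determine $\alpha$.

\begin{lem}\label{lem:translates}
Let $N$ be a number field, and let $\alpha,\alpha'\in\OO_N$ be distinct. Then the square roots of the elements $(\alpha+c)(\alpha'+c)$, for $c\in\Z$, generate an infinite extension of $N$.
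\end{lem}

\begin{proof}
Let $w\in X_N$ be a prime not dividing $\alpha-\alpha'$. As $\Z$ is dense in $\Z_{p_w}$, there is $c\in\Z$ with $\ord_w(\alpha+c)=1$. Then $\ord_w(\alpha'+c)=0$, so $w$ ramifies in the extension. There are infinitely many such $w$.
\end{proof}

\begin{thm}\label{thm:integers}
The image of $\rho_L$ is $\OO(\Gamma)$. In particular, $\OO(\Gamma)$ is a subring of $R(\Gamma)$, and $\rho_L:\OO_L\iso\OO(\Gamma)$.
\end{thm}

\begin{proof}
Let $N$ be the Galois closure of $L/\Q$. A prime number splits completely in $L$ if and only if it does so in $N$. Hence $X_N$ is the set of primes above $X_L$, and $N_w=L_v=\Q_{p_v}$ whenever $w\in X_N$ lies above $v$. By (F4), $X_N$ has density $1$. Recall also that, for odd $p$, a $p$-adic unit is a square if and only if its residue is a square.

Let $\alpha\in\OO_L$. Then $\rho_L(\alpha)$ satisfies (a), since the minimal polynomial of $\alpha$ splits over $\OO_N$. It satisfies (b) with $\chi=\chi_{\alpha+c}$; if $\alpha+c=0$, the condition is empty.

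Conversely, let $x\in\OO(\Gamma)$. For each $c\in\Z$, write the character in (b) as $\chi_{b_c}$ with $b_c\in L^\times$. Thus, for $v\in X_L$ with $x_v+c\neq0$,
\begin{equation}\label{eq:b}
x_v+c\ \text{ is a square in }\F_{p_v}\iff b_c\ \text{ is a square in }L_v.
\end{equation}
Take $f$ as in (a). After removing repeated factors, we may assume that $f$ is separable. Let $E$ be its splitting field. By (a) and Hensel's lemma, all but finitely many of the prime numbers that split completely in $N$ also split completely in $NE$. By (F4), $NE=N$, so the roots of $f$ lie in $\OO_N$. For each root $\alpha$, put
$$
E_\alpha:=N\Big(\sqrt{b_c(\alpha+c)}\ :\ c\in\Z\Big),\qquad d_\alpha:=[E_\alpha:N]\leq\infty.
$$

\emph{Step 1: we have $\sum_\alpha1/d_\alpha\geq1$.} Let $Y_\alpha$ be the set of $w\in X_N$ such that $\alpha\bmod w=x_v$, where $v$ is the prime of $L$ below $w$. Since $f(x)=0$, the sets $Y_\alpha$ cover $X_N$. Fix $c$ with $\alpha+c\neq0$. For all but finitely many $w\in Y_\alpha$, both $b_c$ and $\alpha+c$ are units at $w$. By \eqref{eq:b}, these units are both squares or both non-squares in $N_w$, so their product is a square. Therefore, in any finite subextension of $E_\alpha/N$, all but finitely many primes of $Y_\alpha$ split completely. By (F4), the upper Dirichlet density of $Y_\alpha$ is at most $1/d_\alpha$. Summing over $\alpha$ gives the inequality.

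\emph{Step 2: some root $\alpha$ lies in $\OO_L$ and has $d_\alpha=1$.} For distinct roots $\alpha,\alpha'$, the field $E_\alpha E_{\alpha'}$ contains the square roots of all the $(\alpha+c)(\alpha'+c)$. By Lemma \ref{lem:translates}, at most one $d_\alpha$ is finite. By Step 1, there is then exactly one root $\alpha$ with $d_\alpha=1$. As the $b_c$ lie in $L$, every conjugate of $\alpha$ over $L$ has the same property. Hence $\alpha\in\OO_L$.

\emph{Step 3: for this root, $x=\rho_L(\alpha)$.} Let $v\in X_L$, put $y:=\alpha\bmod v$, and suppose that $x_v\neq y$. Choose a non-square $t\in\F_{p_v}$, and choose $c\in\Z$ with $y+c=(x_v-y)/(t-1)$ in $\F_{p_v}$. Then
$$
x_v+c=t(y+c)\neq0,
$$
so exactly one of $x_v+c$ and $y+c$ is a square. On the other hand, $b_c(\alpha+c)$ is a square in $N$, and hence in $L_v$. So $y+c$ is a square if and only if $b_c$ is a square in $L_v$. This contradicts \eqref{eq:b}.
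\end{proof}

\begin{proof}[Proof of Theorem \ref{THM2}]
If $G\cong G_K^n$ with $n\geq2$, then $G^2\cong G_K^2$. By Theorem \ref{thm:integers}, $\OO(G^2)\cong\OO_K$, and its field of fractions is isomorphic to $K$.
\end{proof}

\section{Reconstruction of \texorpdfstring{$K_m$}{Km}}

In this section we prove Theorem \ref{THM1}. Let $m\geq0$ and $n\geq m+2$. For the moment, let $G=G_K^n$.

The open subgroups $U\subset G$ containing $G^{[m]}$ correspond to the finite subextensions $L$ of $K_m/K$. For such $L$ we have $G_L^{[2]}\supset G_K^{[m+2]}\supset G_K^{[n]}$. Hence $U^2=G_L^2$, and Sections 2 and 3 apply to $U^2$.

\begin{lem}\label{lem:transition}
Let $V\subset U$ be open subgroups of $G$ containing $G^{[m]}$, with fixed fields $M\supset L$, and let $\res:\HH^1(U)\to\HH^1(V)$ be the restriction map. Then
$$
R(U^2)\to R(V^2),\qquad x\mapsto\big(x_{\res^{-1}(W)}\big)_{W\in X(V^2)},
$$
is a well-defined ring homomorphism. It sends $\rho_L(\alpha)$ to $\rho_M(\alpha)$ for all $\alpha\in\OO_L$.
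\end{lem}

\begin{proof}
Let $w\in X_M$, and let $v$ be the prime of $L$ below it. Then $v\in X_L$, $p_v=p_w$ and $L_v=M_w$. Hence $\res^{-1}(W_w)=W_v$ and $\alpha\bmod v=\alpha\bmod w$.
\end{proof}

\begin{defn}
Let $G$ be any profinite group isomorphic to $G_K^n$. We define
$$
F_m(G):=\mathrm{Frac}\Big(\varinjlim_U\ \OO(U^2)\Big),
$$
where $U$ runs over the open subgroups of $G$ containing $G^{[m]}$, and the transition maps are given by the formula in Lemma \ref{lem:transition}.

The construction involves no choices. So an isomorphism $\sigma:G_0\iso G$ induces an isomorphism $F_m(\sigma):F_m(G_0)\iso F_m(G)$ by transport of structure, compatibly with composition. We let $g\in G$ act on $F_m(G)$ through the inner automorphism $h\mapsto ghg^{-1}$. With this action, every $F_m(\sigma)$ is $\sigma$-equivariant.
\end{defn}

The next lemma is needed only for assertion (4). It amounts to the uniqueness statement in Theorem \ref{thm:ST}, and we include a direct proof.

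\begin{lem}\label{lem:rigid}
Let $m\geq2$. A field automorphism $\tau$ of $K_m$ which commutes with every element of $G_K^m$ is the identity.
\end{lem}

\begin{proof}
The automorphism $\tau$ preserves the fixed field of each subgroup of $G_K^m$, that is, each intermediate field of $K_m/K$. Let $\alpha\in K_{m-1}$ be an algebraic integer, and put $L=K(\alpha)$. For every $c\in\Z$, $\tau$ preserves $L$ and $L(\sqrt{\alpha+c})\subset K_m$, so $(\alpha+c)(\tau\alpha+c)$ is a square in $L$. By Lemma \ref{lem:translates}, $\tau\alpha=\alpha$. Thus $\tau$ is trivial on $K_{m-1}$.

As $m\geq2$, the field $K_{m-1}$ contains all roots of unity. By Kummer theory, $K_m$ is obtained from it by adjoining all roots of all its elements. Let $y^r=a\in K_{m-1}^\times$ with $r\geq1$. Let $e$ be the number of roots of unity in $K(a)$, and choose $z\in K_m$ with $z^e=y$. Then $\zeta:=\tau z/z$ is a root of unity. For $g\in\Gal(K_m/K(a))$, the root of unity $gz/z$ is fixed by $\tau$, so $g\zeta=\tau(gz)/gz=\zeta$. Hence $\zeta\in K(a)$, and $\tau y/y=\zeta^e=1$.
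\end{proof}

\begin{proof}[Proof of Theorem \ref{THM1}]
By Theorem \ref{thm:integers} and Lemma \ref{lem:transition}, the maps $\rho_L$ combine to a field isomorphism
$$
\rho:K_m\iso F_m(G_K^n).
$$
We check that $\rho$ is equivariant. Let $g\in G_K^n$, and let $U$ correspond to a finite subextension $L$ of $K_m/K$. Conjugation by $g$ carries $U$ to the subgroup with fixed field $gL$. It transports $\chi_a$ to $\chi_{ga}$, and hence $W_v$ to $W_{gv}$. So it sends $\rho_L(\alpha)$ to the family whose component at $gv$ is $\alpha\bmod v=g\alpha\bmod gv$. This family is $\rho_{gL}(g\alpha)$, as required.

For $\theta:G\iso G_K^n$, put $\iota_\theta:=\rho^{-1}\circ F_m(\theta)$. This is a $\theta$-equivariant isomorphism $F_m(G)\iso K_m$. It follows that the action of $G$ factors through $G^m$, and that (1) and (2) hold. Assertion (3) holds by construction. Finally, two $\theta$-equivariant isomorphisms $F_m(G)\iso K_m$ differ by an automorphism of $K_m$ commuting with $G_K^m$. For $m\geq2$ they coincide, by Lemma \ref{lem:rigid}. Applying this to $\theta\circ\sigma$ gives the uniqueness of $F_m(\sigma)$, which proves (4).
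\end{proof}

\begin{rem}
The two extra steps in Theorem \ref{THM1} are used as follows. For a finite subextension $L$ of $K_m/K$, the first step supplies the quadratic characters of $L$ and its abelian extensions $M$. The second supplies the quadratic characters of each $M$, and detects the relations between cup products in Lemma \ref{lem:brauer}. Passing from the primes to the field costs no further step.
\end{rem}

\end{document}
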